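\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\be}{\mathbf e}

\title{Random walks in degenerate random conductances:\\ a shape theorem for the spread of infection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of $\Z^d$, $d\ge2$, i.i.d.\ conductances, and let a stationary Poisson system of particles perform independent random walks on the weighted graph. An infection passes between particles that share a site. Gracar and Stauffer proved that it spreads with positive speed when the conductances are uniformly elliptic. We assume only that the edges of positive conductance form a supercritical percolation, and prove that the infected region grows linearly with a deterministic convex limit shape. No ellipticity or moment condition is needed. If particles recover at a small rate, we show that with probability close to one the infection survives and spreads at almost the same speed.
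\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\{\mu_e\}$ be i.i.d.\ \emph{conductances} with values in $[0,\infty)$, indexed by the undirected nearest-neighbor edges of $\Z^d$. An edge is \emph{open} if its conductance is positive. Our only assumption is
\begin{equation}\label{eq:pc}
\PP[\mu_e>0]>p_c,
\end{equation}
where $p_c$ is the critical probability of bond percolation. The open edges then form a unique infinite cluster $\cC_\infty$. For $a>0$, let $\cC^a\subseteq\cC_\infty$ be the union of the infinite clusters of edges with conductance at least $a$.

Put $\mu_x=\sum_{y\sim x}\mu_{x,y}$ and fix $\lambda_0>0$. At time $0$ each site $x$ holds an independent Poisson number of particles with mean $\lambda_0\mu_x$. The particles move independently, jumping from $x$ to $y$ at rate $\mu_{x,y}/\mu_x$, so the system is stationary and reversible. We condition on $0\in\cC_\infty$ and add an infected particle at the origin. The infection is transmitted instantly between particles on the same site. Let $W_t$ be the set of sites holding an infected particle at time $t$, let $V_t=\bigcup_{s\le t}W_s$, and let $I_t$ be a point of $W_t$ with maximal $\ell^1$ norm.

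\begin{thrm}\label{thm:shape}
Assume \eqref{eq:pc}. There is a deterministic compact convex set $\BB\subset\R^d$, with the origin in its interior, such that the following hold almost surely.
\begin{enumerate}
\item[(i)] For all $\delta\in(0,1)$, all $a>0$ and all large $t$,
\[
(1-\delta)t\BB\cap\cC^a\subseteq V_t\subseteq(1+\delta)t\BB .
\]
\item[(ii)] $W_t/t\to\BB$ in Hausdorff distance. In particular,
\[
\lim_{t\to\infty}\frac{\|I_t\|_1}{t}=v_*:=\max_{v\in\BB}\|v\|_1\in(0,\infty).
\]
\item[(iii)] If the positive conductances are bounded away from $0$ and $\infty$ (so that $\cC^a=\cC_\infty$ for small $a$), then for all $\delta\in(0,1)$ and all large $t$, every particle located in $(1-\delta)t\BB\cap\cC_\infty$ at time $t$ is infected.
\end{enumerate}
\end{thrm}

For constant conductances, Kesten and Sidoravicius proved linear growth \cite{KS05} and then the shape theorem \cite{KS08}. Gracar and Stauffer \cite{GS1}, using their Lipschitz surface \cite{GS2}, proved $\liminf\|I_t\|_1/t>0$ when all conductances lie in an interval $[C_M^{-1},C_M]$. Their local mixing theorem allows closed edges, but their results on the infection do not. The Lipschitz surface method has since given local survival on $\Z^d$ \cite{BS}, and has been carried over to uniformly elliptic fractal graphs \cite{DGG} and to Brownian particles \cite{G26}. Dauvergne and Sly \cite{DS} proved linear growth on $\Z^d$ when infected and healthy particles have different jump rates. To our knowledge, a limiting speed was not known for any non-constant law of $\mu_e$, and positive speed was not known without uniform ellipticity, even on the Bernoulli percolation cluster. Theorem \ref{thm:shape} covers the whole supercritical range. The set $\cC^a$ in (i) cannot in general be replaced by $\cC_\infty$; see Remark \ref{rem:sharp}.

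Now suppose that each infected particle also recovers at rate $\gamma$, after which it can be infected again. Survival for small $\gamma$ was proved for constant conductances in \cite{KS06} (for a slightly different infection rule), and for uniformly elliptic conductances, with some positive speed, in \cite{GS1}. We remove the ellipticity assumption and identify the speed in the limit $\gamma\to0$.

\begin{thrm}\label{thm:recov}
Assume \eqref{eq:pc}. For every $\delta>0$ there is $\gamma_0>0$ such that, for all $\gamma\in(0,\gamma_0)$, with probability at least $1-\delta$ the infection survives forever and
\[
(1-\delta)v_*\le\liminf_{t\to\infty}\frac{\|I_t\|_1}{t}\le\limsup_{t\to\infty}\frac{\|I_t\|_1}{t}\le v_*.
\]
\end{thrm}

We do not prove a shape theorem for fixed $\gamma>0$.

The main obstacle is trapping. Small conductances can destroy the Gaussian heat kernel bounds behind local mixing. Large conductances can make the walk subdiffusive and the mean density of particles infinite. We therefore use neither local mixing nor a Harnack inequality. Instead we pass the infection from particle to particle so that it performs a random walk in conductances of our own choosing, which keep it near a given site. This gives the next theorem, which says that the infection can be led anywhere at almost linear speed.

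Extend the trajectories to all real times, and leave out the added particle. An \emph{infection path} is a function $\pi:[s,t]\to\Z^d$ obtained by following finitely many particles in succession, changing particle only when the two share a site. It \emph{starts} at $(\pi(s),s)$ and \emph{ends} at $(\pi(t),t)$. A \emph{link} from $\pi$ to $\pi'$ is an infection path from the start of $\pi$ to the end of $\pi'$. We write $|\cdot|$ for the Euclidean norm and $B(x,r)$ for closed Euclidean balls. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-b})$ for every $b>0$.

\begin{thrm}\label{thm:link}
Assume \eqref{eq:pc}. Fix $\varepsilon\in(0,1)$ and $a>0$, and put $r=n^\varepsilon$. W.o.p.\ the following hold for all $x,y\in B(0,n^2)$ and $s,t\in[-n^2,n^2]$ with $t-s\ge r(|x-y|+r)$. Let $U$ be the $r$-neighborhood of the segment $[x,y]$.
\begin{enumerate}
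\item[(i)] There is an infection path $\pi:[s,t]\to U$ with $\pi(s)\in B(x,r)$ and $\pi(t)\in B(y,r)$. If $y\in\cC^a$, there is also an infection path that starts in $B(x,r)$ at time $s$ and ends at $y$ by time $t$.
\item[(ii)] Let $\pi,\pi'$ be infection paths of diameter at least $r$, with time intervals in $[-n^2,n^2]$. If $\pi$ ends at $(x,s)$ and $\pi'$ starts at $(y,t)$, there is a link from $\pi$ to $\pi'$ inside the union of $U$ and the ranges of $\pi$ and $\pi'$.
\end{enumerate}
\end{thrm}

Single particles move at most diffusively, so distant slabs are almost independent, and Theorem \ref{thm:link} bridges the gaps between slabs at sublinear cost. This makes crossing times almost subadditive, which yields linear growth and the limit shape together.

Several ideas come from earlier work. Switching between particles to create a drift, and counting chains of particles to bound the speed, are from \cite{KS05}. Approximate subadditivity in half-spaces, followed by a passage through exposed points, is the strategy of \cite{KS08}. The independence of distant slabs is a form of the lateral decoupling used in \cite{ABHS}. Our description of the environment relies on Mathieu's bound on holes \cite{M}.

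Section \ref{sec:est} contains the estimates on the environment and on displacements. Section \ref{sec:steer} proves Theorem \ref{thm:link}, Section \ref{sec:shape} constructs $\BB$, and Section \ref{sec:spread} proves Theorems \ref{thm:shape} and \ref{thm:recov}. The standard results that we use are stated in the appendix as (A1)--(A6).

\section{The environment and displacement estimates}\label{sec:est}

Let $\omega$ be the Poisson process of two-sided trajectories and $\nu$ its intensity measure given $\mu$. We write $\PP$ for the law of $(\mu,\omega)$ and $\PP^\mu$ for the law given $\mu$. The added particle plays no role until Section \ref{sec:spread}. The law $\PP$ is invariant under lattice translations, time shifts and time reversal. Since no two jumps are simultaneous, reversal maps infection paths to infection paths. Particles jump into $x$ at total mean rate $\lambda_0\mu_x$, so
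\begin{equation}\label{eq:visit}
\nu(\text{trajectories visiting $x$ in a given time interval of length $T$})\le\lambda_0\mu_x(1+T).
\end{equation}

Throughout, $n$ is a large real number and constants $c,C$ do not depend on it. Our w.o.p.\ bounds are uniform in the sites and times involved, so we may take union bounds over polynomially many of them. Set
\[
\ell=\lceil(\log n)^{3/4}\rceil,\qquad h=(\log n)^2,\qquad D=(\log n)^3 .
\]
Then $C^\ell=n^{o(1)}$, whereas $\exp(-c\ell^{3/2})$ decays faster than any power of $n$.

Given a constant $M$, call a site \emph{tame} if all its edges have conductance in $\{0\}\cup[1/M,M]$. A \emph{tame path} is an open path through tame sites. A tame site is \emph{regular} if at least $\ell^{3/2}$ sites can be reached from it by tame paths of length at most $\ell$.

\begin{lemma}\label{lem:core}
If $M$ is large enough, then w.o.p.\ there is a set $\cK$ of regular sites such that:
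\begin{enumerate}
\item[(a)] every open path in $B(0,n^3)$ of diameter at least $D$ visits $\cK$;
\item[(b)] every point of $B(0,n^3)$ is within distance $D$ of $\cK$;
\item[(c)] any two sites of $\cK\cap B(0,n^3)$ within distance $4D$ are joined by a tame path of length at most $D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu_e=\xi_e\zeta_e$, where $\xi_e$ indicates that $e$ is open and the $\zeta_e>0$ are i.i.d.\ and independent of $\xi$. Consider the edges $e$ such that $\zeta_f\in[1/M,M]$ for every edge $f$ touching $e$, including $e$ itself. They form a finitely dependent field, independent of $\xi$, whose density tends to $1$ as $M\to\infty$. By (A1), for large $M$ we can therefore construct a percolation $\Gamma$ as in (A3) all of whose edges have tame endpoints. Let $\Gamma_\infty$ be its infinite cluster.

For $z\in\Z^d$, the \emph{cell} of $z$ is $\ell z+[0,\ell)^d$, and $Q_z=\ell z+[-3\ell,3\ell]^d$. Call $z$ \emph{good} if
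\begin{itemize}
\item its cell contains a regular site,
\item every open path in $Q_z$ of diameter at least $\ell$ contains a regular site, and
\item any two regular sites of $Q_z$ are joined by a tame path of length at most $A\ell$.
\end{itemize}
For a large constant $A$, the probability that $z$ is good tends to $1$. Indeed, by (A2) and the ergodic theorem, with probability tending to $1$ the cell meets $\Gamma_\infty$ and each site of $\Gamma_\infty\cap Q_z$ has at least $c\ell^d$ sites within $\Gamma$-distance $\ell$. All these sites of $\Gamma_\infty\cap Q_z$ are then regular, which gives the first property. By (A3), open connected sets that meet $Q_z$ and avoid $\Gamma_\infty$ have at most $(\log\ell)^C$ sites. This gives the second property. It also shows that each regular site of $Q_z$ is joined to $\Gamma_\infty$ by a tame path of length at most $(\log\ell)^C$, so the third follows from (A2).

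Whether $z$ is good depends on conductances within distance $C\ell$ of $\ell z$. By (A1), for large $n$ the good sites contain a Bernoulli site percolation with a fixed parameter close to $1$. Let $\mathcal Z$ be its infinite cluster, and let $\cK$ be the set of regular sites in $\bigcup_{z\in\mathcal Z}Q_z$. By (A2), w.o.p.\ the components of $\Z^d\setminus\mathcal Z$ meeting $B(0,n^3)$ have diameter at most $h$. Since $D/\ell\gg h$, a lattice path in $B(0,n^3)$ of diameter at least $D/2$ enters the cell of some $z\in\mathcal Z$, and hence has a subpath in $Q_z$ of diameter at least $\ell$. This proves (a) and (b). If $z,z'$ are adjacent, then $Q_z$ contains the cell of $z'$. So (c) follows from the bound in (A2) on distances in $\mathcal Z$.
\end{proof}

We fix such an $M$, choose $\cK$ as a function of $\mu$, and call it the \emph{core}. The next lemma shows that the speed is finite. In particular, only finitely many particles are infected in finite time.

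\begin{lemma}\label{lem:speed}
There is $c_*$ such that w.o.p.\ every infection path starting in $B(0,n^3)\times[-n^3,n^3]$ moves at most distance $c_*u+h$ in its first $u$ units of time, for all $u\ge0$.
\end{lemma}

\begin{proof}
Fix a site $x$ and integers $s$ and $k\ge h-1$. It suffices to bound by $2e^{-k}$ the probability that an infection path starts at $x$ during $[s,s+1]$ and reaches distance $k$ by time $s+T$, where $T=2k/c_*$.

If such a path uses a particle twice, we can follow that particle in between. So we may assume that each particle is used during a single time interval. Erasing loops chronologically, we obtain a self-avoiding path of $k$ edges from $x$. Its edges are crossed at increasing times, and the edges assigned to any one particle are consecutive.

Choose $M_1$ so that $4d\,\PP[\mu_e>M_1]^{1/2}\le e^{-1}$. Outside an event of probability $e^{-k}$, each of the at most $(2d)^k$ self-avoiding paths has $j=\lceil k/2\rceil$ edges of conductance at most $M_1$. Fix such edges and a division of them into consecutive blocks. The $\nu$-intensity for one trajectory to cross the edges of a block at prescribed times is at most $\lambda_0M_1$. Indeed, the first edge $f$ is crossed at mean rate $\lambda_0\mu_f$, and a given particle makes each later jump at rate at most $1$. Apply the Mecke formula to the distinct particles, integrate over ordered times, and sum over divisions. The expected number of such crossings is at most
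\[
(2d)^k(1+\lambda_0M_1)^j\,T^j/j!,
\]
which is at most $e^{-k}$ if $c_*$ is large.
\end{proof}

\begin{lemma}\label{lem:disp}
Let $x,y$ be tame, let $T\ge1$, and put $J=T+|x-y|$. The trajectories that visit both $x$ and $y$ during a given time interval of length $T$ have $\nu$-measure at most $CJ^2\exp(-c|x-y|^2/J)$.
\end{lemma}

\begin{proof}
By symmetry suppose that $x$ is visited first. After its first visit to $x$, the trajectory is a random walk. It makes more than $2J$ jumps in time $T$ with probability at most $e^{-J/3}$. By (A4) it hits $y$ within $2J$ jumps with probability at most $4J\sqrt{\mu_y/\mu_x}\exp(-|x-y|^2/4J)$. Multiply by \eqref{eq:visit} and use $\mu_x,\mu_y\le2dM$.
\end{proof}

The \emph{trace} of $\omega$ in a space-time region is the collection of maximal pieces of trajectories in that region. It determines the infection paths inside the region.

\begin{lemma}\label{lem:decouple}
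Let $S_1,\dots,S_k\subseteq B(0,n^2)$, $k\le n$, be at mutual distances at least $3n^{0.6}$. Under $\PP$, the total variation distance between the joint law of the traces in the regions $S_i\times[0,n^{1.1}]$ and the product of their laws is $O(n^{-b})$ for every $b$, uniformly in the sets.
\end{lemma}

\begin{proof}
Let $\omega_i$ consist of the trajectories that stay within distance $n^{0.6}$ of $S_i$ during $[0,n^{1.1}]$, restricted to that interval. Given $\mu$, the $\omega_i$ are independent, and their laws depend on disjoint sets of edges. So they are independent under $\PP$. On the event of Lemma \ref{lem:core}, a trajectory that visits $S_i\times[0,n^{1.1}]$ and is not in $\omega_i$ visits two sites of $\cK\cap B(0,2n^2)$ whose distance lies between $n^{0.6}/2$ and $2n^{0.6}$. By Lemma \ref{lem:disp}, w.o.p.\ there is no such trajectory. Thus w.o.p.\ the $i$th trace equals that of $\omega_i$ for every $i$.
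\end{proof}

\section{Linking infection paths via steering}\label{sec:steer}

Fix $\varepsilon$ and $a$ as in Theorem \ref{thm:link}; we may assume $a\le1/M$. Fix $b>0$. We show that the conclusion of the theorem has probability at least $1-n^{-b}$ for large $n$. Put $\tau=r^{1/(2d+4)}$. Conditional estimates below are uniform over environments satisfying Lemma \ref{lem:core}.

Assign the particles independently and uniformly to $q+1$ \emph{populations}, where $q$ is a constant chosen later. Given $\mu$, these are independent Poisson systems. Populations $1,\dots,q$ are \emph{primary}, and population $0$ is \emph{spare}. A \emph{primary path} is an infection path that uses only primary particles.

Call $x$ \emph{deep} if $\mu_x>h$, and put $\bar\mu_x=\min(\mu_x,h)$. A population is \emph{rich} at a given time if, for all $x\in B(0,3n^2)$:
\begin{itemize}
\item if $x$ is deep, it holds at least $2+\mu_x/h$ particles of the population;
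\item if $x$ is regular, at least two particles of the population are at sites joined to $x$ by tame paths of length at most $\ell$.
\end{itemize}
The numbers of particles that stay at the various sites throughout a unit time interval are independent Poisson variables with means $c\mu_x$. So each requirement fails during such an interval with probability at most $e^{-ch}$ or $e^{-c\ell^{3/2}}$ respectively. Hence, for every $\mu$, w.o.p.\ all populations are rich throughout $[-3n^2,3n^2]$. Moreover, w.o.p.\ at most $h$ jumps into any regular site of $B(0,3n^2)$ occur in any unit subinterval. Indeed, by \eqref{eq:visit} their number is dominated by a compound Poisson variable with a uniformly bounded exponential moment.

\begin{lemma}\label{lem:trial}
Let $\sigma$ be a stopping time at which some given populations are rich. Let a regular site $z\in B(0,3n^2)$ and a time $t\in[\sigma+\ell,\sigma+\ell+1]$ be determined at time $\sigma$. With conditional probability at least $n^{-o(1)}$, the site $z$ holds a particle of each of these populations at time $t$. We may require in addition that a given particle, located at $z$ at time $\sigma$, does not move during $[\sigma,t]$.
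\end{lemma}

\begin{proof}
In each population choose a particle, other than the given one, with a tame path of length $j\le\ell$ to $z$. During $[\sigma,t]$ it makes exactly the $j$ jumps of that path with probability at least $e^{-\ell-1}(2dM^2)^{-\ell}$. The given particle stays put with probability at least $e^{-\ell-1}$. These events are conditionally independent.
\end{proof}

\subsection{Tags}

Fix a population and a particle at a site $y$ at some time. We construct two processes started at $y$, called \emph{tags}. They use only that particle, the population and independent auxiliary randomness.

The \emph{free tag} moves as follows. At a site that is not deep, it stays on its current particle and jumps with it. At a deep site $x$ holding $\eta$ particles of the population, each time one of them jumps the tag goes along with probability $\mu_x/(h\eta)$. Otherwise it remains at $x$ on one of the others. Richness makes this possible. The free tag is thus the Markov chain with jump rates $\mu_{x,x'}/\bar\mu_x$, which is reversible for $\bar\mu$.

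For the \emph{steered tag} we assume $y\in\cK\cap B(0,2n^2)$. Put $\rho=(4dM^2)^{-\ell-1}=n^{-o(1)}$. For $x$ in the open cluster of $y$, let $\varphi(x)$ be the least number of regular sites, endpoints included, on an open path from $y$ to $x$. Define new conductances on this cluster by
\[
\tilde\mu_{x,x'}=\mu_{x,x'}\exp\{-\rho\min(\varphi(x),\varphi(x'))\}.
\]
Let $P$ and $\tilde P$ be the discrete-time transition kernels of $\mu$ and $\tilde\mu$. If $x$ is not regular, the minimum equals $\varphi(x)$ for every open edge at $x$, so $\tilde P(x,\cdot)=P(x,\cdot)$. If $x$ is regular, the minimum is $\varphi(x)$ or $\varphi(x)-1$. Then $\tilde P(x,\cdot)\ge e^{-\rho}P(x,\cdot)$, and so
\[
\tilde P(x,\cdot)=(1-\rho)P(x,\cdot)+\rho\,Q(x,\cdot)
\]
for a probability measure $Q(x,\cdot)$ on the open neighbors of $x$.

Away from regular sites the steered tag moves like the free tag. When it arrives (or starts) at a regular site $x$ on a particle $w$, it samples $x'$ from $Q(x,\cdot)$. It also selects a particle $w'\ne w$ of the population with a tame path of length at most $\ell$ to $x$. Consider the event that, before $w$ next jumps, $w'$ follows this path to $x$ and then jumps to $x'$. Its conditional probability is at least $\rho$, and we thin it with an auxiliary coin so that its probability is exactly $\rho$. If the thinned event occurs, the tag makes the last jump with $w'$. Otherwise it jumps with $w$. The direction of the jump of $w$ is independent of this event, so the next site has law $\tilde P(x,\cdot)$.

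Thus the jump chain of the steered tag is the random walk in the conductances $\tilde\mu$. Given the past, its mean holding time at any site $x$ is at most $\bar\mu_x/\mu_x$.

Both tags are infection paths as long as the population is rich and they stay in $B(0,3n^2)$. When this fails, we finish any step in progress at a site that is not deep. We then continue the tag artificially, with the same jump kernel and independent exponential holding times of mean $\bar\mu_x/\mu_x$. The distributional statements above therefore hold unconditionally.

Say that $z$ is \emph{close} to $y$ if they are joined by a path of at most $D^{d+1}$ edges, each of conductance at least $a$. This includes $z=y$.

\begin{lemma}\label{lem:tag}
Let $z$ be close to $y$. With conditional probability at least $1-\tau^{-1/3}$, the steered tag jumps to $z$ at least $\tau^{1/4}$ times within time $\tau/2$ and before leaving $B(y,\tau)$.
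\end{lemma}

\begin{proof}
By Lemma \ref{lem:core}(a), $\varphi(x)\ge|x-y|/(2D)-1$ for $x\in B(y,\tau)$. Consider an excursion from $y$, stopped if it leaves $B(y,\tau)$. By (A5), its mean number of visits to $x$ is at most
\[
\tilde\mu_x/\tilde\mu_y\le C\mu_x\exp\{-\rho|x-y|/2D\}.
\]
So its mean duration is at most $C\sum_x\bar\mu_x\exp\{-\rho|x-y|/2D\}\le Ch(D/\rho)^d=n^{o(1)}$. To leave the ball, it must visit a core site $x$ with $\tau/2\le|x-y|\le\tau$. This has probability at most $C\tau^d\exp(-\rho\tau/4D)$, which decays faster than any power of $n$.

Suppose $z\ne y$. Since $\rho D^{d+1}\to0$, the edges of the path from $y$ to $z$ have $\tilde\mu\ge a/2$. By (A5), the excursion hits $z$ or leaves the ball with probability at least $cD^{-d-1}$. So it hits $z$ with probability $n^{-o(1)}$. If $z=y$, every completed excursion ends with a jump to $z$.

Now run $\lceil\tau^{1/2}\rceil$ excursions. W.o.p.\ none leaves the ball and at least $\tau^{1/4}$ contain a jump to $z$. By Markov's inequality, their total duration exceeds $\tau/2$ with probability at most $\tau^{-1/2}n^{o(1)}$.
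\end{proof}

The failure probability here is only polynomially small, because a single tag can be trapped. This is why we use several primary populations.

\subsection{Hubs}

A \emph{hub} is a point $(y,t)\in\cK\times\Z$ at which every primary population has a particle. Let $\Lambda=B(0,2n^2)\times[-2n^2,2n^2]$.

\begin{lemma}\label{lem:hub}
If $q$ is large enough, then with probability at least $1-n^{-b}/2$ the following statements and their time reversals hold.
\begin{enumerate}
\item[(H1)] If $y\in\cK$, every set $\{y\}\times[s,s+\tau]\subset\Lambda$ contains a hub.
\item[(H2)] If $(y,t)\in\Lambda$ is a hub and $z$ is close to $y$, a primary path in $B(y,\tau)$ leads from $(y,t)$ to $z$ by time $t+\tau$. If $z\in\cK$, it can be chosen to end at a hub $(z,t')$ with $t<t'\le t+\tau$.
\item[(H3)] If $(y,t),(y,t')\in\Lambda$ are hubs and $t'-t\ge\tau^{2d+3}$, an infection path in $B(y,\tau^2)$ leads from the first to the second.
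\item[(H4)] If $(x,s)\in\Lambda$, $s\in\Z$, and an infection path from $(x,s)$ leaves $B(x,r/4)$ at a time $s'\le2n^2$, then an infection path in $B(x,r/4)$ leads from $(x,s)$ to a hub by time $s'+\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reversibility it suffices to treat the forward statements. For (H1), apply Lemma \ref{lem:trial} in successive disjoint time intervals ending at integer times.

For (H2) and (H4) we use repeated trials. Fix a starting point, a ball and a target subset of $\cK$, and consider all infection paths (or all primary paths) from that point inside the ball. At the first time $\sigma$ that one of them is in the target, apply Lemma \ref{lem:trial} at that site, with $t=\lceil\sigma\rceil+\ell$ and the particle carrying the path. Success extends the path to a hub. Repeat at the first such time after $\sigma+\ell+2$, and so on. The trials do not overlap. So w.o.p.\ the following holds:
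\begin{quote}
$(*)$ If these paths visit the target at $\tau^{1/8}$ times in $[-2n^2,2n^2+\tau]$ that are at least $\ell+2$ apart, then one of them reaches a hub in the target at most $\ell+1$ after the last of these times.
\end{quote}

\emph{Proof of (H2).} From the hub, start one steered tag in each primary population. These tags are conditionally independent. So with probability at least $1-\tau^{-q/3}$, one of them has the property in Lemma \ref{lem:tag}. We choose $q$ so that this survives a union bound over $y,t,z$, with total error $o(n^{-b})$. On the event that all populations stay rich, this tag is a primary path, which proves the first claim. If $z\in\cK$, at most $h$ jumps into $z$ occur per unit time. So the $\tau^{1/4}$ visits include $\tau^{1/8}$ that are $\ell+2$ apart, and $(*)$ applies with target $\{z\}$.

\emph{Proof of (H4).} By Lemma \ref{lem:core}(a), before leaving $B(x,r/4)$ the path visits at least $r/(20D)$ core sites at mutual distances greater than $D$. By Lemma \ref{lem:speed} these visits are at least $\ell+2$ apart in time. Apply $(*)$ with target $\cK$.

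\emph{Proof of (H3).} We first bound a return probability. Let $p_u$ be the transition kernel of the free tag killed on leaving $B=B(y,\tau^2)$. To leave $B$ from $y$, the tag must visit at least $\tau^2/(3D)$ core sites, where its holding times are exponential with mean $1$. So it survives until time $\tau$ with probability at least $1/2$. For $u\le2\tau$, reversibility and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:return}
p_u(y,y)=\bar\mu_y\sum_x\frac{p_{u/2}(y,x)^2}{\bar\mu_x}\ge\frac{\bar\mu_y}{4\bar\mu(B)}\ge\frac{c}{h\tau^{2d}} .
\end{equation}

Condition on the primary populations, and suppose that (H2) and its reversal hold. Iterating them with $z=y$ gives two sequences of hubs at $y$, each with time gaps at most $\tau$. Those of the first are reached from $(y,t)$, and those of the second lead to $(y,t')$, by primary paths in $B(y,\tau)$. Divide $[t,t']$ into windows of length $4\tau$. In each window choose a time $u_1$ of the first sequence in the second quarter, and a time $u_2$ of the second sequence in the third quarter.

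Use Lemma \ref{lem:trial} to bring a spare particle to $(y,u_1)$, and start from it a free tag in the spare population. If the tag stays in $B$ and is at $y$ at time $u_2$, it completes the required path. As long as the spare population is rich, \eqref{eq:return} shows that each window succeeds with conditional probability at least $n^{-o(1)}\tau^{-2d}$. There are at least $\tau^{2d+2}/5$ windows, so w.o.p.\ one succeeds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Work on the events of Lemmas \ref{lem:core} and \ref{lem:hub}, and of Lemma \ref{lem:speed} and its reversal. Let $z,z'\in\cK$ be within distance $3r/4$ of $x$ and $y$ respectively. By Lemma \ref{lem:core}(b), there is a sequence of at most $|x-y|+2r$ core sites from $z$ to $z'$ that stays within distance $D$ of $[z,z']$ and has steps of length at most $4D$. Consecutive sites are close, by Lemma \ref{lem:core}(c). Hence (H2) leads from a hub at $z$ to a hub at $z'$, inside $U$, in time at most $\tau(|x-y|+2r)$.

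For (i), take $z,z'$ within distance $D$ of $x,y$. Start from a hub at $z$ during $[s-\tau,s]$, given by (H1). Use (H2) to stay near $z$ until time $s$ has passed, then travel to $z'$, and then stay near $z'$ until time $t$ has passed. If $y\in\cC^a$, follow a self-avoiding path of edges with conductance at least $a$ from $y$ until it leaves $B(y,D)$. It contains a core site, which we take as $z'$. Then $y$ is close to $z'$, and (H2) leads from $z'$ to $y$.

For (ii), note that $\pi$ is not contained in $B(x,r/2-1)$. Let $s_0$ be the first integer time after its last entrance into this ball. By Lemma \ref{lem:speed}, $s_0\le s$ and $|\pi(s_0)-x|\ge r/3$. So $\pi$ leaves $B(\pi(s_0),r/4)$ by time $s$. By (H4), the start of $\pi$ is joined to a hub $(z,t_1)$ with $|z-x|\le3r/4$ and $t_1\le s+\tau$. Symmetrically, a hub $(z',t_2)$ with $|z'-y|\le3r/4$ and $t_2\ge t-\tau$ is joined to the end of $\pi'$. From $(z,t_1)$ we reach a hub at $z'$ by time
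\[
s+\tau(|x-y|+2r+1)\le t_2-\tau^{2d+3}.
\]
Now (H3) joins this hub to $(z',t_2)$. All the added pieces lie in $U$.
\end{proof}

\section{Crossing times and the limit shape}\label{sec:shape}

From now on $r=r_n=n^{1/(100d)}$. An infection path is \emph{long} if its diameter is at least $r$ and its time interval lies in $[-n^2,n^2]$. Links can be chained as follows. A long path whose ends are at least $3r$ apart can be cut into two long halves. A link to its first half and a link from its second half then meet at the cutting point.

\begin{thrm}\label{thm:twopoint}
There is a compact convex set $\BB\subseteq B(0,c_*)$, with the origin in its interior, such that for each $\delta\in(0,1)$ the following hold w.o.p.
\begin{enumerate}
\item[(a)] Every infection path that starts in $B(0,n)\times[0,n]$ and lasts at most time $n$ has displacement in $(1+\delta)n\BB$.
\item[(b)] Let $\pi,\pi'$ be long. If $\pi$ ends in $B(0,\sqrt n)$ by time $\sqrt n$, and $\pi'$ starts in $(1-\delta)n\BB$ at a time at least $(1-\delta/2)n$, there is a link from $\pi$ to $\pi'$.
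\end{enumerate}
\end{thrm}

Put $\beta=0.95$. Let $\be$ be a unit vector, $m$ a length, $z\in\Z^d$ and $s\in\R$. We define two kinds of \emph{crossing from $(z,s)$}. Both are infection paths that start in $B(z,m^\beta)$ at a time at least $s$.
\begin{itemize}
\item A \emph{plane crossing} stays in $\{x\in B(z,m^{3/2}):-m^\beta\le(x-z)\cdot\be\le m+m^\beta\}$ and ends at a site $x$ with $(x-z)\cdot\be\ge m-m^\beta$.
\item A \emph{point crossing} stays within distance $m^\beta$ of the segment $[z,z+m\be]$ and ends in $B(z+m\be,m^\beta)$.
\end{itemize}
For large $m$, a point crossing is also a plane crossing. Let $T_m(\be)$ and $T'_m(\be)$ be the earliest times at which a plane crossing and a point crossing from $(0,0)$ end.

\begin{lemma}\label{lem:sub}
There is $C_0$ such that $T'_n(\be)\le C_0n$ w.o.p., uniformly in $\be$. For each $\be$ there is $\kappa(\be)\in[1/c_*,C_0]$ such that $T_n(\be)/n\to\kappa(\be)$ in probability and, for each $\delta>0$, $T_n(\be)\le(\kappa(\be)+\delta)n$ w.o.p.
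\end{lemma}

\begin{proof}
Let $T_m$ denote either crossing time. All estimates up to \eqref{eq:iter} are uniform in $\be$. By Theorem \ref{thm:link}(i), $T_m<m^{1.02}$ w.o.p.\ in $m$. Put $b_m=\mathbb E[\min(T_m,m^{1.02})]/m$.

Let $m\in[n^{0.8},n^{0.9}]$, and put $L=m+4m^\beta$, $k=\lfloor n/L\rfloor$ and $g=10\,r\,m^\beta$. Define points $(z_i,s_i)$ recursively from $(z_0,s_0)=(0,0)$. Let $X_i$ be the time after $s_i$ needed for a crossing of length $m$ from $(z_i,s_i)$, truncated at $m^{1.02}$, and put $s_{i+1}=s_i+X_i+g$. For point crossings, let $z_{i+1}$ be a lattice point nearest to $(i+1)L\be$. For plane crossings, let it be a lattice point nearest to the orthogonal projection of the end of the $i$th crossing onto $\{x\cdot\be=(i+1)L\}$. Ties are broken by a fixed rule, and if truncation occurs we project $z_i$ instead.

For $0\le i<k$, the $i$th crossing is determined by $(z_i,s_i)$ and the trace in $S_i\times[0,n^{1.1}]$, where
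\[
S_i=\{x\in B(0,n^2):\ -m^\beta-\sqrt d\le x\cdot\be-iL\le m+m^\beta+\sqrt d\}.
\]
These slabs satisfy the hypothesis of Lemma \ref{lem:decouple}. Under the product law of the traces, $(z_i,s_i)$ is independent of the $i$th trace. By stationarity the $X_i$ are then i.i.d.\ with mean $mb_m$. By Hoeffding's inequality, w.o.p.\ none of them is truncated and
\[
\sum_{i<k}X_i\le km\,(b_m+n^{-0.01}).
\]
By Lemma \ref{lem:decouple} the same holds under $\PP$.

The end of each crossing is within distance $7m^\beta$ of the start of the next, and precedes it by time at least $g$. So Theorem \ref{thm:link}(ii) chains the crossings together. The result is a crossing of length $n$ of the same kind, because $L+m^\beta+r\ll n^\beta$ and $km^{3/2}\ll n^{3/2}$. Since $kg\le n^{0.99}$, we obtain
\begin{equation}\label{eq:upper}
T_n\le(b_m+2n^{-0.01})\,n\quad\text{w.o.p.}
\end{equation}
Hence, for large $n$,
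\begin{equation}\label{eq:iter}
b_n\le b_m+3n^{-0.01}\qquad\text{for all }m\in[n^{0.8},n^{0.9}].
\end{equation}

The intervals $[(10/9)^j,(5/4)^j]$, $j\ge1$, cover $[10/9,\infty)$. So any $n\ge m^{10/9}$ can be reached from $m$ by iterating \eqref{eq:iter}, which gives
\[
b_n\le b_m+3\sum_{i\ge1}m^{-0.01(10/9)^i}.
\]
The sum tends to $0$ as $m\to\infty$, so $b_n$ converges. Taking one fixed large $m$ and using $b_m\le m^{0.02}$ shows that $b_n$ is eventually bounded uniformly in $\be$. With \eqref{eq:upper} this gives $C_0$.

For plane crossings let $\kappa(\be)=\lim b_n$. Then \eqref{eq:upper} gives the w.o.p.\ upper bound. The variables $Y_n=\min(T_n,n^{1.02})/n$ therefore satisfy $\mathbb E(Y_n-\kappa)_+\to0$. Since also $\mathbb EY_n\to\kappa$, they converge to $\kappa$ in $L^1$. Finally, $\kappa\ge1/c_*$ by Lemma \ref{lem:speed}.
\end{proof}

We can now reduce the time needed for a link to linear order.

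\begin{lemma}\label{lem:linear}
There is $C_1$ such that w.o.p.\ the following holds for all $x,y\in B(0,n^{3/2})$. If a long path $\pi$ ends at $(x,s)$, a long path $\pi'$ starts at $(y,t)$, and $t-s\ge C_1|x-y|+n^{0.99}$, then there is a link from $\pi$ to $\pi'$.
\end{lemma}

\begin{proof}
Put $m=|x-y|$. If $m\le n^{0.9}$, use Theorem \ref{thm:link}(ii). Otherwise, by Lemma \ref{lem:sub} and a union bound over sites and integer times, there is a point crossing of length $m$ from $(x,\lceil s+m\rceil)$ towards $y$ that takes time at most $C_0m$. Since $r(m^\beta+r)\le m$, Theorem \ref{thm:link}(ii) links $\pi$ to its first half and its second half to $\pi'$, provided $C_1=C_0+3$.
\end{proof}

The next lemma shows that removing the restriction to a slab does not make the infection faster.

\begin{lemma}\label{lem:nofast}
Fix $\be$, write $\kappa=\kappa(\be)$, and let $0<\delta<\kappa$. W.o.p.\ no infection path starting in $B(0,n^2)\times[-n^2,n^2]$ advances by $n$ or more in direction $\be$ within time $(\kappa-\delta)n$.
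\end{lemma}

\begin{proof}
A \emph{run} is an infection path $\pi$ on an interval $[t,t']$ such that $(\pi(u)-\pi(t))\cdot\be\ge-1$ for all $u$ and $(\pi(t')-\pi(t))\cdot\be\ge m-2$. It is \emph{fast} if $t'-t\le(\kappa-\delta/2)m$. Let $p_m$ be the probability that a fast run starts in $B(0,m)\times[0,m]$.

\emph{Step 1: $p_m\to0$.} Fix a small $\theta>0$. Cover $B(0,m)\times[0,m]$ by a number, bounded in terms of $\theta$, of cylinders $B(y_0,\theta m)\times[t_0-\theta m,t_0+\theta m]$. For one such cylinder, let $z$ be a lattice point nearest to $y_0-3\theta m\be$, and put $s=t_0-(5C_0+2)\theta m$. Every site $y\in B(y_0,\theta m)$ satisfies $(y-z)\cdot\be\ge\theta m$ and $|y-z|\le5\theta m$. By Lemma \ref{lem:sub}, w.o.p.\ in $m$, for each such $y$ there is a point crossing of length $|y-z|$ from $(z,s)$ towards $y$ that ends by time $t_0-2\theta m$.

Suppose that a fast run starts in the cylinder, at the site $y$. Theorem \ref{thm:link}(ii) at scale $m$ links the point crossing to it. The link stays in $\{(x-z)\cdot\be\ge-m^\beta\}$. Stop it when $(x-z)\cdot\be\ge m-m^\beta$ for the first time. By Lemma \ref{lem:speed}, we obtain a plane crossing of length $m$ from $(z,s)$. It ends by time
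\[
s+\bigl(\kappa-\delta/2+(5C_0+3)\theta\bigr)m\le s+(\kappa-\delta/4)m
\]
if $\theta$ is small. By Lemma \ref{lem:sub}, the probability of such a crossing tends to $0$.

\emph{Step 2: counting.} By stationarity and a union bound, it suffices to consider paths that start at the origin during $[0,1]$. By Lemma \ref{lem:speed} we may assume that they stay in $B(0,n^2)$. Take $m=n^{0.9}$, $L=m+m^\beta$ and $k=\lfloor n/L\rfloor$, and for $0\le i<k$ let
\[
S_i=\{x\in B(0,n^2):iL\le x\cdot\be\le iL+m\}.
\]
Suppose that $\pi$ advances by $n$ within time $(\kappa-\delta)n$. Consider its last sojourn in $S_i$ before it first passes beyond $S_i$. This gives a run inside $S_i$, starting at some point $(x_i,t_i)$. These $k$ runs occupy disjoint time intervals, in order. Since $km\sim n$, at least $\delta'k$ of them are fast, for a constant $\delta'>0$.

Tile space-time by cubes of side $m/d$. By Lemma \ref{lem:speed}, the sequence of cubes containing the points $(x_i,t_i)$ starts next to the origin and has total $\ell^1$ variation at most $Ck$, measured in cubes. There are at most $e^{C'k}$ such sequences. For a given cube, the event that a fast run inside $S_i$ starts in it depends only on the trace in $S_i\times[0,n^{1.1}]$ and has probability at most $p_m$. Under the product law of the traces, the union of these events over all sequences and all choices of fast indices has probability at most
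\[
e^{C'k}\,2^k\,p_m^{\delta'k}\le e^{-k}.
\]
Lemma \ref{lem:decouple}, applied once to this union, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twopoint}]
Define
\[
\BB=\{v\in\R^d:\ v\cdot\be\le1/\kappa(\be)\text{ for every unit vector }\be\}.
\]
This set is closed and convex, and $B(0,1/C_0)\subseteq\BB\subseteq B(0,c_*)$. By compactness, finitely many of the defining half-spaces have their intersection inside $(1+\delta/2)\BB$. Lemma \ref{lem:nofast} in these finitely many directions gives (a).

Fix $\be$ and $\theta>0$. W.o.p.\ a plane crossing of length $n/\kappa(\be)$ from $(0,0)$ ends by time $(1+\theta)n$. By (a), its displacement divided by $n$ lies in
\[
\{u\in(1+\theta)^2\BB:\ u\cdot\be\ge1/\kappa(\be)-\theta\}.
\]
These compact sets are therefore nonempty. As $\theta\downarrow0$ they decrease to the set of maximizers of $u\cdot\be$ on $\BB$. If $v$ is an exposed point of $\BB$, we can choose $\be$ so that $v$ is the only maximizer. Thus, for every exposed point $v$ and every $\theta>0$,
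\begin{equation}\label{eq:exposed}
\text{w.o.p.\ an infection path leads from $B(0,\theta n)$ to $B(nv,\theta n)$ within $[0,(1+\theta)n]$.}
\end{equation}

To prove (b), fix $\theta<1/(4C_0)$ so small that
\[
(1+\theta)(1-\delta)+4(d+2)C_1\theta\le1-\delta/2,
\]
and put $n'=(1-\delta)n$. By (A6), $\BB$ has a finite $\theta$-dense subset consisting of convex combinations $v=\sum_jp_jv_j$ of at most $d+1$ exposed points, with all $p_j>0$. Fix one such $v$, and let $y_j$ be a lattice point nearest to $n'\sum_{i\le j}p_iv_i$, with $y_0=0$.

Choose successive time intervals of lengths $(1+\theta)p_jn'$, starting from time $0$ and leaving a gap of length $4C_1\theta n$ before each. By \eqref{eq:exposed} and stationarity, w.o.p.\ the $j$th interval contains an infection path $\pi_j$ whose ends are within $\theta p_jn'+O(1)$ of $y_{j-1}$ and $y_j$. These ends are at distance of order $n$ from each other, since $|v_j|\ge1/C_0$. If $\pi'$ starts within distance $\theta n'$ of $n'v$, all spatial gaps in the sequence $\pi,\pi_1,\pi_2,\dots,\pi'$ are at most $3\theta n$. So Lemma \ref{lem:linear} chains the sequence into a link from $\pi$ to $\pi'$.
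\end{proof}

\section{Spread of the infection}\label{sec:spread}

Let $\Omega_0$ be the event that $0\in\cC_\infty$ and the number $\eta$ of particles of $\omega$ at $(0,0)$ is positive. Given $\mu$, adding a particle at the origin changes the law of $\omega$ by the density $\eta/(\lambda_0\mu_0)$. So the model of the introduction is absolutely continuous with respect to $\PP$ restricted to $\Omega_0$, with the particles at $(0,0)$ declared infected. We work on $\Omega_0$ under $\PP$. Without recovery, a particle is infected at time $t$ exactly when an infection path leads from $(0,0)$ to its position at that time.

We first check that the infection is not trapped at the start.

\begin{lemma}\label{lem:start}
Almost surely on $\Omega_0$, for all large $n$ there is a long infection path from $(0,0)$ that ends in $B(0,\sqrt n)$ by time $\sqrt n$.
\end{lemma}

\begin{proof}
Choose $a$ with $\PP[\mu_e\ge a]>p_c$. A finite open path joins $0$ to $\cC^a$, and it continues to infinity along edges of conductance at least $a$. So the effective resistance from $0$ to the complement of $B(0,2r)$ is at most $C(\mu)r^d$. Start a free tag at $(0,0)$, treating all particles as one population. By (A5), its mean exit time from $B(0,2r)$ is at most $C(\mu)hr^{2d}$. By Markov's inequality and richness, the $\PP^\mu$-probability of $\Omega_0$ together with the failure of the tag to provide an infection path leaving this ball by time $\sqrt n$ is at most $C(\mu)n^{-0.4}$. Apply the Borel--Cantelli lemma along powers of $2$. This suffices, since $2r_{n'}\ge r_n$ for $n'\ge n/2$.
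\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Fix rational $\delta\in(0,1/2)$ and $a>0$. Almost surely, the w.o.p.\ events of Theorems \ref{thm:link} and \ref{thm:twopoint} hold for all large integers $n$. Let $t$ be large and $n=\lceil t\rceil$. Theorem \ref{thm:twopoint}(a) gives $V_t\subseteq(1+2\delta)t\BB$.

Let $x\in(1-2\delta)t\BB$ and choose $x'$ with $|x-x'|=4r$. Theorem \ref{thm:link}(i) gives an infection path $\pi'$ on $[t-\sqrt n,t]$ from $B(x',r)$ to $B(x,r)$. It is long and starts in $(1-\delta)n\BB$. By Theorem \ref{thm:twopoint}(b), there is a link to $\pi'$ from the path of Lemma \ref{lem:start}. So $W_t$ meets $B(x,r)$. If $x\in\cC^a$, we can instead take $\pi'$ to end at $x$ by time $t$, so $x\in V_t$. This proves (i) and (ii).

Under the hypothesis of (iii), (A5) shows that a walk on $\cC_\infty$ leaves any ball of radius $r$ in mean time at most $Cr^{2d}$, from any starting site. So w.o.p.\ every particle in $\cC_\infty\cap B(0,n^2)$ at time $s=n-1-\sqrt n$ moves distance at least $r$ by time $n-1$. Consider a particle in $(1-2\delta)t\BB\cap\cC_\infty$ at time $t$. By the reversal of Lemma \ref{lem:speed}, it was in $(1-\delta)n\BB$ at time $s$. Its trajectory on $[s,t]$ can therefore serve as $\pi'$, and the particle is infected at time $t$.
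\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that $\mu_e>0$ almost surely and $\PP[\mu_e\le u]\ge1/\log(1/u)$ for small $u$. Then $\cC_\infty=\Z^d$, and infinitely many sites satisfy $\mu_x\le|x|^{-d-3}$. By \eqref{eq:visit} and the Borel--Cantelli lemma, only finitely many of these are visited by any particle before time $|x|^2$. So the first inclusion in Theorem \ref{thm:shape}(i) fails with $\cC_\infty$ in place of $\cC^a$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:recov}]
Give each trajectory independent recovery marks at rate $\gamma$. Recovery only shrinks the infected set, so the upper bound follows from Theorem \ref{thm:shape}. An infection path that meets no mark still carries the infection. We construct an infinite such path by comparison with oriented percolation.

Let $\delta<1/4$. Choose $v\in(1-2\delta)\BB$ with $\|v\|_1=(1-2\delta)v_*$, and a nonzero vector $u\perp v$ with $\pm u\in(\delta/2)\BB$. For integers $i\ge0$ and $j$ with $i+j$ even, let $x_{ij}$ be a lattice point nearest to $n(iv+ju)$, and let $t_i=(i+1)n$. With $R=2c_*+1$, define the box
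\[
H_{ij}=B(x_{ij},Rn)\times[t_i,t_i+2n].
\]
A \emph{pivot} for $(i,j)$ is a space-time point at which one infection path ends and another starts, both having diameter at least $r$ and lying in $B(x_{ij},\sqrt n)\times[t_i,t_i+\sqrt n]$. Let $E_{ij}$ be the event that
\begin{itemize}
\item there is a pivot for $(i,j)$,
\item every such pivot is joined to every pivot for $(i+1,j\pm1)$ by an infection path in $H_{ij}$, and
\item $H_{ij}$ contains no recovery mark.
\end{itemize}
This event depends only on the marked trace in $H_{ij}$. The first property holds w.o.p.\ by Theorem \ref{thm:link}(i), and the second by Theorem \ref{thm:twopoint}(b) and Lemma \ref{lem:speed}. Only finitely many particles visit $H_{ij}$. So $\PP[E_{ij}]\to1$, uniformly in $(i,j)$, if we let $\gamma\to0$ and then $n\to\infty$. In the same limit, by Lemma \ref{lem:start}, with probability tending to $1$ given $\Omega_0$, the point $(0,0)$ is joined to every pivot for the index $(0,0)$ by a path without marks.

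It remains to control the dependence between boxes. Let $B_{ij}=B(x_{ij},(R+3)n)$. Let $E^\circ_{ij}$ be the event $E_{ij}$ evaluated using only the trajectories that stay in $B_{ij}$ during $[t_i,t_i+2n]$. Given $\theta>0$, call $(i,j)$ \emph{admissible} if every open path in $B_{ij}$ of diameter at least $n/2$ contains a tame site, and $\PP^\mu[E^\circ_{ij}]\ge1-\theta$. This depends only on edges touching $B_{ij}$. On the first of these conditions, Lemma \ref{lem:disp} shows that $E^\circ_{ij}$ and $E_{ij}$ differ with $\PP^\mu$-probability $o(1)$. By Lemma \ref{lem:core} and Markov's inequality, $(i,j)$ is admissible with probability at least $1-\theta$ if $n$ is large and then $\gamma$ is small.

Let $\Delta=\max(|i-i'|,|j-j'|)$. There is a constant $\Delta_0$, independent of $n$ and $\theta$, such that $B_{ij}$ and $B_{i'j'}$ are at distance at least $c\Delta n$ when $\Delta\ge\Delta_0$. Call such pairs of indices \emph{far}. A trajectory that visits the boxes of two far admissible indices visits a tame site in each of the two balls, within a time interval of length $(\Delta+2)n$. By Lemma \ref{lem:disp}, these trajectories have $\nu$-measure at most
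\[
Cn^{2d}(\Delta n)^2e^{-c\Delta n}.
\]
The sum of this bound over all $(i',j')$ far from $(i,j)$ tends to $0$ as $n\to\infty$.

Let $\omega^*$ be $\omega$ with all trajectories that visit two far admissible boxes deleted. Call $(i,j)$ \emph{open} if it is admissible and $E_{ij}$ holds for $\omega^*$. Given $\mu$, an admissible index is open with probability at least $1-2\theta$ for large $n$. Moreover, these events are $\Delta_0$-dependent given $\mu$, since far admissible boxes see disjoint sets of trajectories of $\omega^*$. The admissible indices also form a $\Delta_0$-dependent field. Apply (A1) first to the admissible indices, and then conditionally on $\mu$. The open indices dominate a Bernoulli site percolation whose parameter tends to $1$ as $\theta\to0$.

Choose $\theta$ small, then $n$ large, then $\gamma$ small. With probability as close to $1$ as we wish, there is an infinite oriented open path $(i,j_i)_{i\ge0}$ from the index $(0,0)$. Paths and pivots for $\omega^*$ are also paths and pivots for $\omega$. So, with probability as close to $1$ as we wish given $\Omega_0$, the infection passes through a pivot for every $(i,j_i)$ without meeting a mark. At every large time $t$ there is then an infected particle within $O(n)$ of $x_{i,j_i}$, for some $i=t/n+O(1)$. Since $|j_i|\le i$,
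\[
\liminf_{t\to\infty}\frac{\|I_t\|_1}{t}\ge\|v\|_1-\|u\|_1\ge(1-3\delta)v_* .
\]
The density of the model with respect to $\PP$ does not depend on $\gamma$ or $n$, so the conclusion transfers to the model. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Appendix: Standard results}

\begin{enumerate}
\item[(A1)] \emph{Domination} \cite{LSS}. For every $k$ and $p<1$ there is $p'<1$ such that any $k$-dependent $\{0,1\}$-valued field on the sites or edges of a lattice $\Z^d$, with all marginals at least $p'$, dominates an i.i.d.\ Bernoulli($p$) field.

\item[(A2)] \emph{Chemical distance} \cite[Theorem 1.1]{AP}. In supercritical bond percolation there is $A$ such that the probability that $x$ and $y$ are connected, but at graph distance more than $A|x-y|$, decays exponentially in $|x-y|$. For site percolation with parameter close to $1$, the same bound is a Peierls estimate. So is the exponential tail for the diameter of the component of a given site in the complement of the infinite cluster. In both models it follows that, w.o.p.\ in $N$, any two sites $x,y\in B(0,N^4)$ of the infinite cluster are at graph distance at most $C(|x-y|+\log^2N)$. (If $|x-y|<\log^2N$, pass through a site of the cluster at distance about $3\log^2N$ from $x$.)

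\item[(A3)] \emph{Holes} (\cite[Lemma 3.1]{M}, and \cite[Section 8.4]{Gr} for finite clusters). Let $\Gamma$ be obtained from a supercritical bond percolation $\xi$ by deleting each open edge independently with a sufficiently small probability. Then $\Gamma$ is supercritical. With probability tending to $1$ as $N\to\infty$, every $\xi$-connected set of sites that meets $B(0,N)$ and avoids the infinite cluster of $\Gamma$ has at most $(\log N)^C$ sites.

\item[(A4)] \emph{The Varopoulos--Carne bound} \cite[Theorem 13.4]{LP}. The $j$-step transition probabilities of the discrete-time walk satisfy $P^j(x,y)\le2\sqrt{\mu_y/\mu_x}\,\exp(-|x-y|^2/2j)$.

\item[(A5)] \emph{Networks} \cite[Chapter 2]{LP}. Consider the walk on a network with conductances $\mu$, started at $y$. Its mean number of visits to $x$ before returning to $y$ is at most $\mu_x/\mu_y$. If $Z\not\ni y$ has finite complement, the walk hits $Z$ before returning with probability $1/(\mu_yR(y,Z))$. Here the effective resistance $R(y,Z)$ is at most $\sum1/\mu_e$ along any path from $y$ to $Z$. If the mean holding time at $x$ is $m_x/\mu_x$, the mean hitting time of $Z$ is at most $R(y,Z)\sum_{x\notin Z}m_x$.

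\item[(A6)] \emph{Exposed points} \cite[Theorems 17.1 and 18.7]{R}. A point of a compact convex set in $\R^d$ is \emph{exposed} if it is the unique maximizer of a linear functional on the set. Convex combinations of at most $d+1$ exposed points are dense in the set.
\end{enumerate}

\end{document}
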